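\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage[french,british]{babel}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem*{rema}{Remark}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\PV}{\mathbb P^{d-1}}
\newcommand{\bV}{\breve V}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}

\begin{document}

\begin{center}
{\Large\textbf{Choquet--Deny theorems for linear random walks and the classification of harmonic Radon measures}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
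\end{center}

\tableofcontents

\selectlanguage{british}
{\small
\section*{Abstract}

Let $\mu$ be a probability measure on $GL(d,\mathbb R)$ whose support generates a strongly irreducible and proximal semigroup. We study the equation $\mu*\eta=\eta$, where $\eta$ is an arbitrary positive Radon measure on the space of non zero vectors up to sign. If $\mu$ has a logarithmic moment and its dominant Lyapunov exponent $L_\mu$ is non positive, we show that the solutions form a cone of dimension at most two, spanned by homogeneous measures. One of them lies above the Furstenberg measure. The other, when it exists, is the Pareto measure which governs the tails of affine stochastic recursions. No growth condition, density or exponential moment is assumed. If $L_\mu>0$, two opposite situations occur. For a class of Zariski dense walks on $SL(d,\mathbb R)$, which includes finitely supported ones if $d\geq3$, there are again exactly two minimal solutions. For a finitely supported walk on a Fuchsian group we find all the minimal solutions: one is homogeneous, and the others form a continuum of atomic measures. The main tool is the lifting of a harmonic measure from vectors to matrices.

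\selectlanguage{french}
\section*{R\'esum\'e}

Soit $\mu$ une probabilit\'e sur $GL(d,\mathbb R)$ dont le support engendre un semigroupe fortement irr\'eductible et proximal. Nous cherchons toutes les mesures de Radon positives $\eta$, sur l'espace des vecteurs non nuls au signe pr\`es, telles que $\mu*\eta=\eta$. Si $\mu$ a un moment logarithmique et si $L_\mu\leq 0$, elles forment un c\^one de dimension au plus deux, engendr\'e par des mesures homog\`enes. Si $L_\mu>0$, nous donnons une classe de marches pour lesquelles cette conclusion subsiste. Pour les marches \`a support fini sur un groupe fuchsien, nous d\'eterminons les solutions minimales, qui sont toutes atomiques sauf une.
}
\selectlanguage{british}

\medskip
\noindent
\textbf{Key words and phrases:} Choquet--Deny theorem, random matrices, stationary Radon measure, Martin boundary, Pareto asymptotics.

\section{Introduction, statement of results}

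Let $V=\mathbb R^d$, $d\geq2$, be a Euclidean space, let $\mu$ be a probability measure on $G=GL(V)$, and let $T$ be the closed subsemigroup generated by $\supp\mu$. If the $g_n$ are independent with law $\mu$, the products $S_n=g_n\cdots g_1$ define a random walk on the space
\[\bV=(V\setminus\{0\})/\{\pm\Id\}=\PV\times\mathbb R_+^*.\]
A non zero positive Radon measure $\eta$ on $\bV$ is \emph{harmonic} if
\[\mu*\eta=\eta. \tag{H}\]
It is \emph{minimal} if, in addition, every harmonic measure $\eta'\leq\eta$ is proportional to $\eta$. Our purpose is to solve (H) with no assumption on the growth of $\eta$ at $0$ or at infinity, and with no regularity assumption on $\mu$.

For $d=1$ this is the equation of Choquet and Deny. Deny's theorem \cite{De} says that, in the non arithmetic case, the minimal solutions are the measures $\ell^s(dt)=t^{-s-1}dt$ with $\int|g|^sd\mu(g)=1$. Its proof rests on the fact that $\mu$ acts by dilations, and this is lost if $d>1$. For such $d$, equation (H) is satisfied by the limits which occur in the renewal theorems for products of random matrices, and by the tail measure of an affine stochastic recursion (see \cite{GL}).

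We assume throughout that $T$ satisfies condition i-p: no finite union of proper subspaces is $T$-invariant, and $T$ contains a proximal element, i.e.\ one with a simple and strictly dominant eigenvalue. We write $\gamma(g)=\sup(|g|,|g^{-1}|)$ and, if $\log\gamma$ is $\mu$-integrable, we denote by $L_\mu$ the dominant Lyapunov exponent. We set
\[I_\mu=\Big\{s\geq0\ ;\ \int|g|^sd\mu(g)<\infty\Big\},\qquad k(s)=\lim_{n\to\infty}(\mathbb E|S_n|^s)^{1/n}.\]
Guivarc'h and Le Page \cite{GL} have shown that for each $s\in I_\mu$ there is a unique probability $\nu^s$ on $\PV$ such that $\mu*(\nu^s\otimes\ell^s)=k(s)\,\nu^s\otimes\ell^s$, and that $\log k$ is strictly convex. The value $s=0$ gives the solution $\nu\otimes\ell$ of (H), where $\nu=\nu^0$ is the Furstenberg measure and $\ell=\ell^0$. There is at most one $\alpha>0$ in $I_\mu$ with $k(\alpha)=1$; if it exists, it gives the second solution $\nu^\alpha\otimes\ell^\alpha$. We distinguish three cases:
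\begin{enumerate}
\item the contractive case $L_\mu<0$, where the walk tends to $0$;
\item the critical case $L_\mu=0$, where it is recurrent;
\item the expansive case $L_\mu>0$, where it tends to infinity.
\end{enumerate}
In the first two cases the answer is complete.

\begin{theoA}
Assume that $T$ satisfies condition i-p, $\int\log\gamma(g)\,d\mu(g)<\infty$ and $L_\mu\leq0$. If there exists $\alpha>0$ with $k(\alpha)=1$, the Radon solutions of $(H)$ are exactly the measures
\[a\,\nu\otimes\ell+b\,\nu^\alpha\otimes\ell^\alpha\qquad(a,b\geq0).\]
Otherwise they are exactly the multiples of $\nu\otimes\ell$.
\end{theoA}

In particular a harmonic measure which is finite outside the unit ball is a multiple of $\nu^\alpha\otimes\ell^\alpha$, and it can exist only if $\alpha$ does. Thus Pareto's law at infinity, with its exponent and its angular part, is forced by the convolution equation alone.

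The closest earlier result is the Choquet--Deny property of \cite[Theorem 5.17]{GL}. It gives uniqueness among the measures which satisfy an a priori growth bound adapted to $\alpha$, under moment conditions which provide a spectral gap. For bounded harmonic functions one has Kesten's lemma (\cite{Ke}, \cite{Me}). If $\alpha$ exists and $\mu$ has enough moments, one could also approach the contractive case through uniform versions of the renewal theorems of \cite{GL}. Our proof uses neither renewal theorems nor spectral gaps. It applies when $I_\mu=\{0\}$, when $k$ stays below $1$, and when $\alpha$ is an endpoint of $I_\mu$.

Theorem A belongs to the classification theory of stationary measures, which was developed for finite measures by Benoist and Quint \cite{BQ1}. For infinite measures, a classification on $\mathbb T^d\times\mathbb R$ is due to B\'enard \cite{Be}, and a general existence theorem is given in \cite{AHPTZ}.

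The expansive case contains all the i-p measures on $SL(V)$ with a logarithmic moment. For them Lebesgue measure $\mathrm{Leb}$ is a second solution of (H), and we may ask whether there are others. We say that a probability $\mu_0$ on $SO(V)$ has a spectral gap if its convolution operator has norm less than $1$ on the functions of $\mathbb L^2(\PV)$ with zero mean.

\begin{theoB}
Let $\mu_0$ be a probability on $SO(V)$ with a spectral gap. Let $\mu_1$ be a probability on $SL(V)$ whose support is compact and contains a proximal element. If $\varepsilon>0$ is small enough, the Radon solutions of $(H)$ for $\mu=(1-\varepsilon)\mu_0+\varepsilon\mu_1$ are exactly the measures
\[a\,\nu\otimes\ell+b\,\mathrm{Leb}\qquad(a,b\geq0).\]
\end{theoB}

If $d\geq3$, one can take $\mu_0$ finitely supported, by theorems of Drinfeld, Margulis and Sullivan (see \cite{Lu}). Hence Theorem B applies to finitely supported Zariski dense walks. A spectral gap on a compact group was used in a similar way in \cite{BQ2} to obtain smooth Furstenberg measures.

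For discrete groups the situation is quite different. Let $\Gamma\subset SL(2,\mathbb R)$ be discrete, non elementary and finitely generated. It is word hyperbolic, and each point $\xi$ of its Gromov boundary $\partial\Gamma$ defines a line $H_\xi\subset\mathbb R^2$ in the limit set of $\Gamma$. We denote by $\cK(g,\xi)$ the Martin kernel of the random walk on $\Gamma$ (see subsection 5.3).

\begin{theoC}
Assume that $\mu$ has finite support and that this support generates $\Gamma$ as a semigroup. For $\xi\in\partial\Gamma$ and $v\notin H_\xi$, the formula
\[\eta_{\xi,v}=\sum_{g\in\Gamma}\cK(g,\xi)\,\delta_{g^{-1}v}\]
defines a minimal harmonic Radon measure on $\bV$. Two such measures are proportional if and only if the pairs $(\xi,v)$ are in the same $\Gamma$-orbit. Up to a factor, the only other minimal harmonic measure is $\nu\otimes\ell$.
\end{theoC}

If $\Gamma$ is cocompact, the minimal measures are therefore parametrized by the unit tangent bundle of the associated surface, together with one more point. This contrasts with Furstenberg's theorem \cite{Fu2}, according to which Lebesgue measure is then the only $\Gamma$-invariant Radon measure up to a factor. As a harmonic measure, Lebesgue measure is a mixture of atomic ones.

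The construction of $\eta_{\xi,v}$ works in every dimension for projective Anosov groups (Proposition \ref{prop:atomic}). Hence, in the expansive case, the answer is not determined by the Zariski closure of $T$. We do not obtain a classification for an arbitrary expansive $\mu$; this remains open.

We sketch the proof of Theorem A for $L_\mu<0$. We lift a minimal measure $\eta$ to a harmonic measure $\zeta$ on the space of non zero matrices. Multiplication on the right commutes with the walk on this space, and it plays the role that dilations play in Deny's proof. Minimality then forces the image of $\zeta$ under $M\mapsto My$ to be proportional to $\eta$ for every $y$ in the closure of a $T$-orbit, and we find in this closure two collinear vectors whose ratio is a given dominant eigenvalue. The use of eigenvalues to obtain quasi-invariance under dilations is familiar from the study of horospherical measures (\cite{Sa}, \cite{LL}), and orbit closures of this kind were studied in \cite{GU}. In the critical case we combine Hopf's ratio theorem with contraction, following the method of \cite{BBE}. Theorem C rests on Ancona's inequalities; for a related use of the Martin boundary see \cite{Sh}.

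Section 2 contains general facts. Theorem A is proved in sections 3 and 4, and Theorems B and C in section 5.

\section{Harmonic measures and backward trajectories}

\subsection{Notation and preliminary results}

We denote by $\bar v$ the direction of $v$ and by $g\cdot x$ the projective action. When the sign is irrelevant we identify $x\in\PV$ with a unit vector. We write $t\cdot\eta$ for the image of $\eta$ under $v\mapsto tv$, and $\mu^p$ for the law of $S_p$. For $z\in\mathbb C$ we set
\[P^z\varphi(x)=\int|gx|^z\varphi(g\cdot x)\,d\mu(g),\]
so that $\mu*(\pi\otimes\ell^s)=(P^s\pi)\otimes\ell^s$ for a measure $\pi$ on $\PV$ and $s\in\mathbb R$. If $h$ is proximal, $\lambda_h$ is its dominant eigenvalue and $\pi_h=\lim\lambda_h^{-n}h^n$.

Besides $\bV$ we use the space $E=(\mathrm{End}\,V\setminus\{0\})/\{\pm1\}$, on which $G$ acts by left multiplication. The matrices of rank one with a given kernel form a copy of $\bV$ in $E$, so that estimates on $E$ apply to $\bV$. On both spaces we denote by $P$ the Markov kernel of the walk and by $U=\sum_{n\geq0}P^n$ its potential kernel, and we write $\theta U=\sum_{n\geq 0}\mu^n*\theta$. For $R>1$ we set
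\[K_R=\{v\in\bV\ ;\ R^{-1}\leq|v|\leq R\},\qquad A_R=\{M\in E\ ;\ R^{-1}\leq|M|\leq R\}.\]

A probability $\sigma$ on $\PV$ is proper if it gives no mass to hyperplanes. By compactness, $\sup_{|u|=1}\sigma\{x\,;\,|\langle u,x\rangle|\leq\delta\}$ then tends to $0$ with $\delta$.

We will use the following consequences of condition i-p. The numbers refer to the arXiv version of \cite{GL}; see also \cite{GR}.
\begin{itemize}
\item[(P1)] (Proposition 2.5.) The numbers $|\lambda_h|$, for $h\in T$ proximal, generate a dense subgroup of $\mathbb R_+^*$. Let $t,\vartheta\in\mathbb R$ and let $\varphi$ be a continuous function of modulus one on $\supp\nu$. If $|gx|^{it}\varphi(g\cdot x)=e^{i\vartheta}\varphi(x)$ on $\supp\mu\times\supp\nu$, then $t=0$, $e^{i\vartheta}=1$ and $\varphi$ is constant.
\item[(P2)] (Proposition 2.5, Theorem 2.6.) For $s\in I_\mu$, $\nu^s$ is the only probability which is an eigenmeasure of $P^s$, and its eigenvalue is $k(s)$. The measure $\nu$ is proper and, for $\varphi$ continuous, $\mathbb E\varphi(S_n\cdot x)$ converges to $\nu(\varphi)$ uniformly in $x$.
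\item[(P3)] (Theorem 3.2, Lemma 3.3.) There are a random point $z\in\PV$ with proper law and random unit vectors $y_n$ such that, a.s.,
\[\lim_{n\to\infty}\ \sup_{|v|=1}\big|\,|S_n|^{-1}S_nv-\langle z,v\rangle y_n\big|=0.\]
\item[(P4)] (Theorem 3.10.) If $\log\gamma$ is integrable, then $n^{-1}\log|S_n|$ converges a.s.\ to $L_\mu=\int\log|gx|\,d\mu(g)d\nu(x)$.
\end{itemize}

\subsection{Minimal measures and dilations}

\begin{lemm}\label{lem:choquet}
Every harmonic measure is an integral of minimal ones.
\end{lemm}

\begin{proof}
Let $\eta$ be harmonic and let $\psi>0$ be continuous with $\eta(\psi)=1$. The Radon measures $\eta'\geq0$ with $\mu*\eta'\leq\eta'$ form a vaguely closed convex cone. Those with $\eta'(\psi)\leq1$ form a compact metrizable convex set, whose non zero extreme points lie on extremal rays of the cone. By Choquet's theorem $\eta$ is an integral of such points. Since $\eta$ is harmonic, almost all of them are harmonic, hence minimal.
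\end{proof}

For a non zero Radon measure $\eta$ on $\bV$, let $D(\eta)$ be the group of those $t>0$ for which $t\cdot\eta$ is proportional to $\eta$. We call $\eta$ homogeneous if $\eta=\pi\otimes\ell^s$ for some $s\in\mathbb R$.

\begin{lemm}\label{lem:dil}
Each of the following conditions implies that $\eta$ is homogeneous.
\begin{enumerate}
\item $|\lambda_h|\in D(\eta)$ for every proximal $h\in T$.
\item There exist unit vectors $u,x$ and $\kappa>0$ such that, for every $p\geq1$ and $\mu^p$-a.e.\ $g$, we have $\kappa|\langle u,gx\rangle|\in D(\eta)\cup\{0\}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Testing the relation $t\cdot\eta=c(t)\eta$ on a function $\varphi\in C_c(\bV)$ with $\eta(\varphi)>0$, we see that $D(\eta)$ is closed and that $c$ is a continuous character. Under condition 1, (P1) gives $D(\eta)=\mathbb R_+^*$ and $c(t)=t^s$. Then $|v|^s\eta$ is invariant under dilations, hence $\eta=\pi\otimes\ell^s$.

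Since $D(\eta)$ is closed, condition 2 extends to every $g\in T$. Let $h\in T$ be proximal. By irreducibility there are $a_1,a_2\in T$ with $\langle u,a_2\pi_ha_1x\rangle\neq0$. The ratios $|\langle u,a_2h^{n+1}a_1x\rangle|/|\langle u,a_2h^na_1x\rangle|$ belong to $D(\eta)$ for $n$ large, and they converge to $|\lambda_h|$. Hence condition 1 holds.
\end{proof}

\begin{lemm}\label{lem:hom}
Assume that $\pi\otimes\ell^s$ is harmonic. If $s\geq0$, then $s\in I_\mu$, $k(s)=1$ and $\pi$ is proportional to $\nu^s$. If $L_\mu<0$, then $s\geq0$.
\end{lemm}

\begin{proof}
We have $P^s\pi=\pi$, hence $\supp\pi$ is $T$-invariant and spans $V$. If $s\geq0$, it follows by compactness that $\int|gx|^sd\pi(x)\geq c|g|^s$ with $c>0$. Integrating against $\mu$ we get $s\in I_\mu$, and (P2) applies. If $s<0$, then $\pi(1)=\int\mathbb E|S_nx|^sd\pi(x)\geq\pi(1)\,\mathbb E|S_n|^s$ for all $n$. This is impossible if $|S_n|\to0$ a.s.
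\end{proof}

\subsection{Backward trajectories and entrance measures}

Let $\eta$ be a harmonic Radon measure on $Z=\bV$ or $Z=E$. For $(v,b)\in Z\times G^{\mathbb N}$ we write $B_n=b_1\cdots b_n$ and $v_n=B_n^{-1}v$. By harmonicity and Kolmogorov's theorem there is a unique measure $\widehat\eta$ on $Z\times G^{\mathbb N}$ under which $(v_n;b_1,\dots,b_n)$ has law $\eta\otimes\mu^{\otimes n}$ for every $n\geq 0$. Then $(v_n,b_{n+1},b_{n+2},\dots;b_1,\dots,b_n)$ has law $\widehat\eta\otimes\mu^{\otimes n}$. For $K$ compact we define the entrance measure
\[\theta_K(\varphi)=\int\varphi(v)\,1_{\{v\in K,\ v_n\notin K\ \forall n\geq1\}}\,d\widehat\eta.\]

\begin{lemm}\label{lem:entr}
Assume that $U(\cdot,K)$ is bounded for every compact $K$. Then $\widehat\eta$-a.e.\ the sequence $v_n$ visits each compact set finitely many times. For a Borel set $F$ and $\varphi\geq0$ we have
\begin{equation}\label{eq:last}
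(1_F\theta_K)U(\varphi)=\int\varphi(v)\,1_{\{(v_n)\text{ visits }K,\text{ and its last visit is in }F\}}\,d\widehat\eta.
\end{equation}
In particular $\theta_KU\leq\eta$, with equality on $K$. If $K_j$ is an exhaustion of $Z$, then $\theta_{K_j}(K)\to0$ for every compact $K$.
\end{lemm}

\begin{proof}
For $K,K'$ compact, $\sum_n\widehat\eta\{v\in K',v_n\in K\}=\int_KU(w,K')\,d\eta(w)$ is finite. This gives the first assertion. The term of index $n$ in the left hand side of (\ref{eq:last}) is the contribution of the trajectories whose last visit to $K$ occurs at time $n$. Finally $\theta_{K_j}(K)\leq\widehat\eta\{v\in K,v_1\notin K_j\}$, which tends to $0$.
\end{proof}

\section{The contractive case}

In this section we prove the following part of Theorem A.

\begin{theo}\label{the:contr}
Assume $\int\log\gamma\,d\mu<\infty$ and $L_\mu<0$. Then every minimal harmonic measure on $\bV$ is proportional to $\nu^s\otimes\ell^s$ for some $s\in I_\mu$ with $k(s)=1$.
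\end{theo}

The proof depends on three lemmas and on a lifting proposition. In view of section 5, we assume in subsections 3.1 and 3.2 only that $\log\gamma$ is integrable and $L_\mu\neq0$.

\subsection{Estimates for the walk on matrices}

\begin{lemm}\label{lem:green}
\begin{enumerate}
\item For every $R>1$, $U(M,tA_R)$ is bounded independently of $M\in E$ and $t>0$.
\item If $R$ is large enough, then $U(M,A_R)\geq\frac12$ for all $M$ with $|M|\geq R^{-1}$ if $L_\mu<0$, and for all $M$ with $|M|\leq R$ if $L_\mu>0$.
\end{enumerate}
\end{lemm}

\begin{proof}
If $L_\mu<0$, then $|S_nM|\leq|S_n||M|$ and $|S_n|\to0$ a.s. If $L_\mu>0$, we have $|S_nM|\geq|M||S_nx|$ for a unit vector $x$ which depends on $M$. By (P3), $|S_nx|\geq|S_n|(|\langle z,x\rangle|-\varepsilon_n)$, where $\varepsilon_n\to0$ does not depend on $x$, and the law of $z$ is proper.

In both cases there exists $n_0$ such that, from any point of $tA_R$, the walk avoids $tA_R$ at all times $n\geq n_0$ with probability at least $\frac12$. By the strong Markov property the mean number of visits is at most $2n_0$. This proves assertion 1.

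Assume $L_\mu<0$ and $|M|>R$. If the walk never visits $A_R$, then for some $n$ and some $i\geq0$ it jumps from the set $\{Re^i<|\cdot|\leq Re^{i+1}\}$ to the set $\{|\cdot|<R^{-1}\}$. This requires $\gamma(g_{n+1})>R^2e^i$. By assertion 1 the probability of this event is at most
\[C\sum_{i\geq0}\mu\{\log\gamma>i+2\log R\},\]
where $C$ does not depend on $R$, and the sum tends to $0$ as $R\to\infty$. The case $L_\mu>0$ is symmetric.
\end{proof}

The next lemma is the point where the sign of $L_\mu$ is essential. It says that the potential of a vector is controlled by the potential of a matrix.

\begin{lemm}\label{lem:comp}
Assume $L_\mu<0$. For $K\subset\bV$ compact and $r>0$, there exist $C,R$ such that
\[U(My,K)\leq C\,U(M,A_R)\]
for all $M\in E$ and $y\in V$ with $|y|\leq r$ and $My\neq0$.
\end{lemm}

\begin{proof}
We take $R$ as in Lemma \ref{lem:green}, so large that $|v|\geq r/R$ on $K$. Let $\tau$ be the first time $n\geq0$ with $|S_nM|\geq R^{-1}$. If $S_nMy\in K$, then $\tau\leq n$. Hence the strong Markov property and Lemma \ref{lem:green} give $U(My,K)\leq C'\mathbb P\{\tau<\infty\}$ and $U(M,A_R)\geq\frac12\mathbb P\{\tau<\infty\}$.
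\end{proof}

\begin{lemm}\label{lem:trans}
There exist $q\geq1$ and $c\in\,]0,1[$ such that, for all $x\in\PV$ and $M_1,M_2\in E$,
\[\mu^q\{g\ ;\ c|M_i|\leq|M_igx|\leq c^{-1}|M_i|\ \text{ for }i=1,2\}\geq\tfrac12.\]
\end{lemm}

\begin{proof}
There are unit vectors $u_i$ with $|M_iy|\geq|M_i||\langle u_i,y\rangle|$ for all $y$. The convergence in (P2) is uniform on compact families of continuous functions, and $\nu$ is proper. Hence there are $\delta>0$ and $q$ with $\mathbb P\{|\langle u,S_q\cdot x\rangle|\leq\delta\}\leq\frac18$ for all unit vectors $u,x$. We choose $r>1$ with $\mathbb P\{\gamma(S_q)>r\}\leq\frac14$, and we take $c=\delta/r$.
\end{proof}

\subsection{Lifting a minimal measure}

For a measure $\zeta$ on $E$ and $y\in V$, we denote by $\zeta^y$ the image under $M\mapsto My$ of the restriction of $\zeta$ to $\{My\neq0\}$. It is a measure on $\bV$, not necessarily locally finite. We have $\zeta^{ty}=|t|\cdot\zeta^y$ for $t\neq0$, and $\mu*\zeta^y=\zeta^y$ if $\zeta$ is harmonic. We set $O=\{|v|\geq1\}$ if $L_\mu<0$, and $O=\{|v|\leq1\}$ if $L_\mu>0$.

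\begin{prop}\label{prop:lift}
Let $\eta$ be a minimal harmonic measure on $\bV$, and let $\theta_j$ be finite measures on $\bV$ such that
\begin{enumerate}
\item[(a)] $\theta_jU\leq\eta$;
\item[(b)] $\theta_j(K)\to0$ for every compact $K$;
\item[(c)] $\inf_j\int U(|w|\Id,A_{R_0})\,d\theta_j(w)>0$ for some $R_0$.
\end{enumerate}
Then there exist a unit vector $x$, a subspace $N\neq V$ and a harmonic Radon measure $\zeta$ on $E$, carried by the matrices with kernel $N$, with the following property. For every $p\geq1$ and $\mu^p$-a.e.\ $g$, the measure $\zeta^{gx}$ is a multiple of $\eta$, possibly zero.

If the $\theta_j$ are carried by $O$, then $N$ can be taken to be a hyperplane.
\end{prop}

\begin{proof}
We let $G$ act on the first factor of $E\times\PV$, and we define measures $\zeta_j$ on this space by
\[\zeta_j(F)=\sum_{n\geq0}\int\mathbb E\,F(|w|S_n,\bar w)\,d\theta_j(w).\]
The image of $\zeta_j\otimes\mu^p$ under $(M,x,g)\mapsto Mgx$ is $(\mu^p*\theta_j)U\leq\theta_jU$. Hence, for every Borel function $\varphi\geq0$ on $\bV$, extended by $\varphi(0)=0$,
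\begin{equation}\label{eq:dom}
\int\varphi(Mgx)\,d\zeta_j(M,x)\,d\mu^p(g)\leq\eta(\varphi).
\end{equation}

\emph{Passage to the limit.} By (\ref{eq:dom}) and Lemma \ref{lem:trans}, $\zeta_j(A_r\times\PV)\leq2\eta(K_{r/c})$ for every $r>1$. After extraction, $\zeta_j$ converges vaguely to a Radon measure $\zeta_\infty$, which is non zero by (c). If $\varphi\in C_c(\bV)$, the function $(M,x)\mapsto\int\varphi(Mgx)d\mu^p(g)$ is continuous. Hence $\zeta_\infty$ also satisfies (\ref{eq:dom}).

\emph{The limit is harmonic.} Let $F$ be continuous, with $0\leq F\leq1$ and support in $A_r\times\PV$. We have
\[\zeta_j(F)=\int F(|w|\Id,\bar w)\,d\theta_j(w)+\zeta_j(PF),\]
and the first term tends to $0$ by (b). The function $PF$ is continuous, but its support need not be compact. If $M\notin A_R$ and $h\in G$, Lemma \ref{lem:trans} applied to $M$ and $hM$ gives
\[F(hM,x)\leq2\int1_{K_{r/c}}(hMgx)\,1_{\bV\setminus K_{cR}}(Mgx)\,d\mu^q(g).\]
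Integrating and using (\ref{eq:dom}), we get
\[\int_{\{M\notin A_R\}}PF\,d\zeta_j\leq2\int_{\bV\setminus K_{cR}}P(v,K_{r/c})\,d\eta(v).\]
The right hand side does not depend on $j$. It tends to $0$ as $R\to\infty$, since $\int P(v,K_{r/c})d\eta(v)=\eta(K_{r/c})$ is finite. It follows that $\zeta_\infty(F)=\zeta_\infty(PF)$.

\emph{The rank.} Assume that the $\theta_j$ are carried by $O$. Their masses are bounded, since (a) and Lemma \ref{lem:green} give $\theta_j(\bV)\leq2\eta(K_R)$. Let $A\subset E$ be a compact set of matrices of rank at least $2$. By (P3), a.s.\ only finitely many of the $S_n$ belong to $\mathbb R_+^*A$. Hence
\[U(t\Id,A)\leq C\,\mathbb P\{tS_n\in A\text{ for some }n\}\]
tends to $0$ as $t\to0$ or $t\to\infty$. With (b) this gives $\zeta_j(A\times\PV)\to0$. Thus $\zeta_\infty$ is carried by matrices of rank one.

\emph{Disintegration.} The map $(M,x)\mapsto\omega=(\ker M,x)$ is $G$-invariant. We disintegrate $\zeta_\infty$ along it, and we write $\zeta_\infty=\int\zeta_\omega\otimes\delta_x\,d\sigma(\omega)$, where $\sigma$ is a probability and the $\zeta_\omega$ are non zero Radon measures on $E$. By uniqueness of the disintegration, almost every $\zeta_\omega$ is harmonic.

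For a Borel set $B$ of pairs $(\omega,g)$, the measure $\int_B\zeta_\omega^{gx}\,d\sigma(\omega)d\mu^p(g)$ satisfies (H), and it is bounded by $\eta$ in view of (\ref{eq:dom}). By minimality it is a multiple of $\eta$. Since $B$ is arbitrary, testing on a countable dense family of functions shows that $\zeta_\omega^{gx}$ is a multiple of $\eta$ for almost every $(\omega,g)$. By Fubini's theorem we can take $\zeta=\zeta_\omega$ for a suitable $\omega$.
\end{proof}

From now on we write $\theta_j$ for the entrance measure of $\eta$ in $K_j$ $(j\geq 2)$. By Lemmas \ref{lem:entr} and \ref{lem:green}, it satisfies (a) and (b).

\begin{coro}\label{cor:up}
Let $\eta$ be minimal. If $\theta_j(O)$ does not tend to $0$, then $\eta$ is proportional to $\nu\otimes\ell$.
\end{coro}

\begin{proof}
After extraction, $\theta_j(O)\geq\delta>0$. By Lemma \ref{lem:green} the measures $1_O\theta_j$ satisfy (c). Hence Proposition \ref{prop:lift} applies with $N=u^\perp$ for some unit vector $u$, and then $\zeta^y=|\langle u,y\rangle|\cdot\zeta^u$ for $y\notin N$.

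It follows that $|\langle u,gx\rangle|\cdot\zeta^u$ is a positive multiple of $\eta$ for $\mu^p$-a.e.\ $g$ with $\langle u,gx\rangle\neq0$. By irreducibility such elements $g$ have positive measure for some $p$. If $g_0$ is one of them, condition 2 of Lemma \ref{lem:dil} holds with $\kappa=|\langle u,g_0x\rangle|^{-1}$. Hence $\eta=\pi\otimes\ell^s$.

For fixed $t>0$, (b) and Lemma \ref{lem:green} give
\[\eta(tK_R)\geq\liminf_j\,(1_O\theta_j)U(tK_R)\geq\delta/2.\]
Since $\eta(tK_R)=t^{-s}\eta(K_R)$, we get $s=0$, and Lemma \ref{lem:hom} concludes.
\end{proof}

\subsection{Homogeneity of the minimal measures}

\begin{proof}[Proof of Theorem \ref{the:contr}]
Let $\eta$ be minimal and let $K$ be compact with $\eta(K)>0$. For $j$ large we have $\theta_jU(K)=\eta(K)$.

Assume first that $T$ is bounded. Then $U(w,K)=0$ if $|w|$ is small. Hence $\eta(K)\leq C\theta_j(O)+o(1)$, and Corollary \ref{cor:up} applies.

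Assume now that $T$ is unbounded. Lemma \ref{lem:comp}, with $M=|w|\Id$ and $y=\bar w$, shows that (c) holds for $j$ large. Let $x,N,\zeta$ be given by Proposition \ref{prop:lift}, and let
\[Y=\{y\in V\ ;\ \zeta^y=c(y)\eta\text{ for some }c(y)\in[0,\infty[\,\}.\]
We show that $Y$ is closed. Let $A\subset E$ be compact and let $\theta_A$ be the entrance measure of $\zeta$ in $A$. If $|y|\leq r$, Lemmas \ref{lem:entr} and \ref{lem:comp} give
\[\zeta\{M\in A\,;\,My\in K\}\leq\int_{\{My\neq0\}} U(My,K)\,d\theta_A(M)\leq C\,\theta_AU(A_R)\leq C\zeta(A_R).\]
Letting $A$ increase to $E$, we see that $c(y)$ is bounded on bounded subsets of $Y$. If $y_i\in Y$ converges to $y$, Fatou's lemma gives $\zeta^y\leq(\liminf c(y_i))\,\eta$. Since $\zeta^y$ satisfies (H), minimality gives $y\in Y$.

Hence $Y$ contains the closure of $Tx$. Let $h\in T$ be proximal with $\lambda=\lambda_h$ and $|\lambda|\neq1$. We choose $c_i\in T$ with $|c_i|\to\infty$ if $|\lambda|<1$, and $|c_i|\to0$ if $|\lambda|>1$. This is possible because $T$ is unbounded and $|S_n|\to0$ a.s. There are integers $n_i\to\infty$ such that, after extraction, $\lambda^{n_i}c_i$ converges to a matrix $\Pi\neq0$. By irreducibility we can choose successively $a_1,a_2,a_3\in T$ so that
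\[y=a_3\Pi a_2\pi_ha_1x\notin N.\]
We have
\[\lim_i a_3c_ia_2h^{n_i}a_1x=y,\qquad\lim_i a_3c_ia_2h^{n_i+1}a_1x=\lambda y,\]
hence $y$ and $\lambda y$ belong to $Y$. Since $y\notin N$, the measures $\zeta^y$ and $\zeta^{\lambda y}=|\lambda|\cdot\zeta^y$ are positive multiples of $\eta$. Thus $|\lambda|\in D(\eta)$. By Lemma \ref{lem:dil} the measure $\eta$ is homogeneous, and Lemma \ref{lem:hom} identifies it.
\end{proof}

\section{The critical case}

\begin{theo}\label{the:crit}
Assume $\int\log\gamma\,d\mu<\infty$ and $L_\mu=0$. Then every harmonic measure on $\bV$ is proportional to $\nu\otimes\ell$.
\end{theo}

Let $\Omega=G^{\mathbb N}$, with the product measure $\mathbb P$ and the shift $\theta$. If $\eta$ is harmonic, the map $\Theta(v,\omega)=(g_1v,\theta\omega)$ preserves $\eta\otimes\mathbb P$. We say that $v$ is \emph{generic} for $\eta$ if, a.s., there are numbers $a_n\to\infty$ such that $a_n^{-1}\sum_{i<n}\delta_{S_iv}$ converges vaguely to $\eta$. The proof depends on two lemmas.

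\begin{lemm}\label{lem:gen}
If $\eta$ is minimal, then $\eta$-a.e.\ $v$ is generic for $\eta$.
\end{lemm}

\begin{proof}
The sequence $\log|S_nx|$ is a Birkhoff sum over the system $(\PV\times\Omega,\nu\otimes\mathbb P)$. This system is ergodic because $\nu$ is the unique stationary probability, and the mean is $0$ by (P4). By Atkinson's theorem \cite{At}, there exists $x$ such that $\liminf|\log|S_nx||=0$ a.s.

For any $v$, (P3) shows that $|S_nv|/|S_nx|$ has a.s.\ a finite positive limit. Hence $S_nv$ a.s.\ returns infinitely often to some $K_j$. These sets have finite measure, so $\Theta$ is conservative.

Let $B$ be $\Theta$-invariant and let $f(v)=\mathbb P\{\omega\,;\,(v,\omega)\in B\}$. By the martingale convergence theorem, $f(S_nv)$ converges a.e.\ to $1_B$. By conservativity, $f(v)$ is a.e.\ a cluster value of this sequence. Hence $1_B(v,\omega)=f(v)$ and $f(gv)=f(v)$ almost everywhere. Then $f\eta$ satisfies (H), and minimality implies that $f$ is constant.

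Thus $\Theta$ is conservative and ergodic. We conclude with Hopf's ratio ergodic theorem (see \cite{Aa}), applied to a countable dense family of test functions.
\end{proof}

\begin{lemm}\label{lem:coupl}
If $v$ is generic for $\eta$ and $v'$ is generic for $\eta'$, then a.s.\ $\eta'$ is proportional to $c\cdot\eta$, where $c=|\langle z,v'\rangle|/|\langle z,v\rangle|$.
\end{lemm}

\begin{proof}
By (P3) we have a.s.\ $0<c<\infty$ and $S_iv'=\pm cS_iv+o(|S_iv|)$. Let $\varphi\in C_c(\bV)$. The difference $\varphi(S_iv')-\varphi(cS_iv)$ tends to $0$ and, for $i$ large, it vanishes unless $S_iv$ lies in a fixed compact set. Hence, with the numbers $a_n$ attached to $v$, the measures $a_n^{-1}\sum_{i<n}\delta_{S_iv'}$ converge vaguely to $c\cdot\eta$. With another normalization they converge to $\eta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the:crit}]
Let $\eta$ be minimal. Since $\mu^p*\eta=\eta$, there is a generic $v$ such that $gv$ is generic for every $p$ and $\mu^p$-a.e.\ $g$. By Lemma \ref{lem:coupl} and Fubini's theorem, there is a value of $z$ for which $|\langle z,gv\rangle|/|\langle z,v\rangle|\in D(\eta)$ for every $p$ and $\mu^p$-a.e.\ $g$. By Lemma \ref{lem:dil}, $\eta$ is homogeneous.

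Lemma \ref{lem:coupl} now shows that any two minimal measures are proportional. By Lemma \ref{lem:choquet} all harmonic measures are proportional, and $\nu\otimes\ell$ is one of them.
\end{proof}

\begin{proof}[Proof of Theorem A]
The measures in the statement satisfy (H). The converse follows from Lemma \ref{lem:choquet} and Theorems \ref{the:contr} and \ref{the:crit}.
\end{proof}

\section{The expansive case}

In this section $\mu$ has compact support in $SL(V)$ and satisfies condition i-p. By Furstenberg's theorem \cite{Fu1} we have $L_\mu>0$.

\subsection{The measures which come from the origin}

\begin{prop}\label{prop:orig}
The measure $\nu\otimes\ell$ is minimal. If $\eta$ is minimal and not proportional to $\nu\otimes\ell$, then $\theta_j\{|v|\leq1\}\to0$, and $|v_n|\to\infty$ $\widehat\eta$-a.e.
\end{prop}

\begin{proof}
The assertion on $\theta_j$ is Corollary \ref{cor:up}. The increments of $\log|v_n|$ are bounded, hence Lemma \ref{lem:entr} shows that $|v_n|$ tends a.e.\ to $0$ or to $\infty$. In the first case, for $j$ large the last visit to $K_j$ is in $O=\{|v|\leq1\}$. By (\ref{eq:last}) and Fatou's lemma, for $K$ compact,
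\[\widehat\eta\{v\in K,\ v_n\to0\}\leq\liminf_j\,(1_O\theta_j)U(K)\leq C\liminf_j\theta_j(O)=0.\]

For the harmonic measure $\nu\otimes\ell$, the increments of $\log|v_n|$ form a stationary sequence with mean $-L_\mu<0$. Hence $v_n\to0$ on a set of positive measure. Therefore some of the minimal components of $\nu\otimes\ell$ are proportional to $\nu\otimes\ell$, which is thus minimal.
\end{proof}

\subsection{Walks with a spectral gap in a compact subgroup}

Let $\mu=(1-\varepsilon)\mu_0+\varepsilon\mu_1$ be as in Theorem B. The closed semigroup generated by $\supp\mu_0$ is a compact group. It is transitive on $\PV$, since the spectral gap excludes non constant invariant functions. Hence $T$ satisfies condition i-p and $\supp\nu=\PV$.

Let $m$ be the rotation invariant probability on $\PV$. Then $\mathrm{Leb}$ is proportional to $m\otimes\ell^{-d}$, and $P^{-d}m=m$. We fix an even integer $l>(d-1)/2$ and we set $\mathcal D=(1+\Delta)^{l/2}$, where $\Delta\geq 0$ is the Laplacian. The Sobolev space $W^l$, with norm $\|\mathcal D\varphi\|_2$, is contained in $C(\PV)$. The proof of Theorem B depends on the following lemma.

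\begin{lemm}\label{lem:spec}
If $\varepsilon$ is small enough, the following properties hold.
\begin{enumerate}
\item There is a positive continuous function $e$ with $P^{-d}e=e$, and the only finite measures fixed by $P^{-d}$ are the multiples of $m$.
\item For $t\neq0$, the spectral radius of $P^{-d+it}$ in $W^l$ is less than $1$.
\end{enumerate}
\end{lemm}

\begin{proof}
The convolution operator of $\mu_0$ commutes with $\mathcal D$. In $W^l$ it is therefore the sum of an operator of rank one and an operator of norm $r_0<1$. Let $C_1$ bound the norms of the operators $\varphi\mapsto|gx|^{-d}\varphi(g\cdot x)$ for $g\in\supp\mu_1$.

If $\chi(x)=|gx|^{it}$, then $\mathcal D(\chi\varphi)=\chi\mathcal D\varphi+\mathcal D'\varphi$, where $\mathcal D'$ has order at most $l-1$. Thus multiplication by $\chi$ is the sum of an isometry of $W^l$ and of an operator which is bounded from $W^l$ to $W^{l+1}$, uniformly for $g\in\supp\mu_1$. By Rellich's theorem, for every $t$, $P^{-d+it}$ is the sum of a compact operator and an operator of norm at most $(1-\varepsilon)r_0+\varepsilon C_1$. We take $\varepsilon$ so small that this number is less than $1$.

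Assume $P^{-d+it}\varphi=\lambda\varphi$ with $\varphi\in W^l$, $\varphi\neq0$ and $|\lambda|\geq1$. Then $|\lambda||\varphi|\leq P^{-d}|\varphi|$. Integrating against $m$, we get $|\lambda|=1$ and $P^{-d}|\varphi|=|\varphi|$. The zero set of a non negative continuous fixed function of $P^{-d}$ is $T$-invariant. Hence such a function is positive or identically zero, and any two of them are proportional.

Equality in the triangle inequality shows that $\psi=\varphi/|\varphi|$ satisfies $|gx|^{it}\psi(g\cdot x)=\lambda\psi(x)$ for $g\in\supp\mu$. By (P1), $t=0$, $\lambda=1$ and $\psi$ is constant. This proves assertion 2, and it shows that the kernel of $1-P^{-d}$ in $W^l$ has dimension at most one.

The operator $1-P^{-d}$ is Fredholm of index zero, and $m$ lies in the kernel of its adjoint. Hence both kernels have dimension one. Since $W^l$ is dense in $C(\PV)$, assertion 1 follows.
\end{proof}

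\begin{proof}[Proof of Theorem B]
Let $\eta$ be minimal and not proportional to $\nu\otimes\ell$. By Lemma \ref{lem:choquet} it suffices to show that $\eta$ is proportional to $\mathrm{Leb}$.

The function $f(v)=e(\bar v)|v|^{-d}$ satisfies $Pf=f$. We consider the Markov kernel $Q\varphi=f^{-1}P(f\varphi)$, which commutes with dilations, and its potential kernel $U_Q$. The measure $\eta_f=f\eta$ is $Q$-invariant.

We first bound the growth of $\eta_f$. By (P2) and (P4), $n^{-1}\mathbb E\log|S_nx|$ converges to $L_\mu>0$ uniformly in $x$. Since $\mu$ has compact support, there exist $n_0$ and $\delta\in\,]0,1[$ with $\sup_x\mathbb E|S_{n_0}x|^{-\delta}<1$. It follows that, for some $r<1$,
\[\int|w|^{d-\delta}Q^n(v,dw)\leq Cr^n|v|^{d-\delta}.\]
Hence the $Q$-chain tends to $0$ a.s., and $U_Q(\cdot,K_R)$ is bounded on $K_R$. By the strong Markov property and scaling, $U_Q(w,tK_R)\leq C$ for all $w$ and $t$. If $R$ is large, the chain cannot jump over $K_R$, so that $U_Q(w,K_R)\geq1$ for $|w|\geq1$.

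Let $\theta_j'$ be the restriction of $f\theta_j$ to $\{|w|>1\}$. By Lemma \ref{lem:entr} and Proposition \ref{prop:orig}, we have $\theta'_jU_Q\leq\eta_f$ and $\theta'_jU_Q(K)\to\eta_f(K)$ for every compact $K$. Hence $\theta_j'(\bV)\leq\eta_f(K_R)$ and
\begin{equation}\label{eq:bounded}
\sup_{t>0}\eta_f(tK_R)<\infty.
\end{equation}

We now use radial Fourier analysis, as in \cite[subsection 5.4]{GL}. Let $\varphi$ be smooth on $\PV$, and let $F(a)=\int e^{ita}\widehat F(t)\,dt$, where $\widehat F$ is smooth with compact support in $\mathbb R\setminus\{0\}$. We set $\Phi(v)=(\varphi/e)(\bar v)F(\log|v|)$. Then
\[Q^n\Phi(v)=e(\bar v)^{-1}\int\widehat F(t)\,|v|^{it}\,(P^{-d+it})^n\varphi(\bar v)\,dt.\]
The operator $P^{-d+it}$ depends continuously on $t$ in norm. Hence Lemma \ref{lem:spec} and compactness give $|Q^n\Phi|\leq Cr_1^n$ with $r_1<1$.

Let $\beta$ bound $\log\gamma$ on $\supp\mu$. Since $F$ decreases rapidly, we also have $|Q^n\Phi(v)|\leq C(\log|v|)^{-2}$ if $|\log|v||\geq2\beta n$. Using (\ref{eq:bounded}) we get
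\[|\eta_f(\Phi)|=|\eta_f(Q^n\Phi)|\leq C(nr_1^n+n^{-1}),\]
hence $\eta_f(\Phi)=0$.

Thus the image of $(\varphi/e)\eta_f$ under $v\mapsto\log|v|$ is a tempered distribution whose Fourier transform is supported at $0$. It is a polynomial, and by (\ref{eq:bounded}) it is a constant. Since $\varphi$ is arbitrary, $\eta_f$ is invariant under dilations. Hence $\eta=\pi\otimes\ell^{-d}$ with $P^{-d}\pi=\pi$, and Lemma \ref{lem:spec} shows that $\pi$ is proportional to $m$.
\end{proof}

\subsection{Walks on hyperbolic groups and atomic measures}

Here $\mu$ has finite support, and this support generates as a semigroup a word hyperbolic group $\Gamma\subset SL(V)$. We assume the following condition.
\begin{itemize}
\item[(B)] To each $\xi\in\partial\Gamma$ corresponds a hyperplane $H_\xi$ such that, if $g_n\to\xi$, then $|g_n^{-1}|\to\infty$ and every cluster value of $g_n^{-1}/|g_n^{-1}|$ has kernel $H_\xi$.
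\end{itemize}
Condition (B) holds for projective Anosov groups (see \cite{BPS}), in particular for Zariski dense Schottky groups in any dimension.

It also holds for the groups of Theorem C. Indeed, let $o$ be a point of the hyperbolic plane, whose boundary is identified with $\mathbb P^1$. By Floyd's theorem \cite{Fl}, the map $g\mapsto go$ extends continuously to an equivariant map $\xi\mapsto H_\xi$ from $\partial\Gamma$ onto the limit set, and the fibres of this map have at most two points.

Let $\cG(g,h)=\sum_{n\geq 0}\mu^n(g^{-1}h)$ be the Green function. We use Ancona's results (\cite{An}; see \cite[sections 24 and 27]{Wo}).
\begin{itemize}
\item[(A1)] For every $r$ there is $C$ such that $\cG(g,g')\leq C\,\cG(g,h)\,\cG(h,g')$ whenever $h$ is within distance $r$ of a geodesic from $g$ to $g'$.
\item[(A2)] The limit $\cK(g,\xi)=\lim_{h\to\xi}\cG(g,h)/\cG(\Id,h)$ exists. Every function $f\geq0$ on $\Gamma$ with $f(g)=\sum_b\mu(b)f(gb)$ can be written as $f=\int\cK(\cdot,\xi)\,d\sigma(\xi)$ for a unique finite measure $\sigma$. The Doob transform $\mathbb P^\xi$ of the right random walk by $\cK(\cdot,\xi)$ converges a.s.\ to $\xi$.
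\end{itemize}
We have the cocycle relation $\cK(gh,\xi)=\cK(g,\xi)\cK(h,g^{-1}\xi)$. A measure $\rho$ on $\partial\Gamma\times\bV$ will be called \emph{conformal} if $g\rho=\cK(g,\cdot)\rho$ for all $g\in\Gamma$, where $\Gamma$ acts diagonally.

\begin{lemm}\label{lem:conf}
Projection on $\bV$ is a bijection from the non zero conformal measures $\rho$ which are finite on compact sets onto the harmonic measures $\eta$. The measure $\eta$ is minimal if and only if $\rho$ is ergodic, and we have $\widehat\eta=\int\delta_v\otimes\mathbb P^\xi\,d\rho(\xi,v)$.
\end{lemm}

\begin{proof}
Let $\eta$ be harmonic and let $A$ be a relatively compact Borel set. The function $f_A(g)=(g\eta)(A)$ is harmonic in the sense of (A2), and
\[\widehat\eta\{v\in A\,;\,b_1,\dots,b_n\}=\mu(b_1)\cdots\mu(b_n)f_A(B_n).\]
By (A2), $B_n$ converges $\widehat\eta$-a.e.\ to a point $\xi\in\partial\Gamma$. The law $\rho$ of $(\xi,v)$ satisfies the stated formula for $\widehat\eta$, and it is the unique measure such that, for all $g$ and $A$,
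\begin{equation}\label{eq:martin}
(g\eta)(A)=\int\cK(g,\xi)1_A(v)\,d\rho(\xi,v).
\end{equation}
Writing $(gh\eta)(A)=(h\eta)(g^{-1}A)$, and using the cocycle relation and uniqueness, we see that $\rho$ is conformal.

Conversely, the projection $\eta$ of a conformal measure satisfies (\ref{eq:martin}). It is harmonic because $\sum_b\mu(b)\cK(b,\xi)=1$.

The bijection is additive. Hence the harmonic measures bounded by $\eta$ correspond to the conformal measures bounded by $\rho$, that is, to the invariant densities with values in $[0,1]$. The assertion on minimality follows.
\end{proof}

\begin{prop}\label{prop:atomic}
Assume condition (B). If $v\notin H_\xi$, then $\eta_{\xi,v}=\sum_g\cK(g,\xi)\delta_{g^{-1}v}$ is a minimal harmonic Radon measure. Two such measures are proportional if and only if the pairs $(\xi,v)$ are in the same orbit. In particular there are uncountably many non proportional minimal measures.
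\end{prop}

\begin{proof}
Let $K\subset\bV$ be compact and let $F=\{g\in\Gamma\,;\,g^{-1}v\in K\}$. If $g_n\in F$ converges to $\xi'\in\partial\Gamma$, then $g_n^{-1}v/|g_n^{-1}|\to0$, hence $v\in H_{\xi'}$. Therefore $\xi$ is not in the closure of $F$.

It follows that the geodesics from points of $F$ to points close to $\xi$ pass within a bounded distance of $\Id$. By (A1), $\cK(g,\xi)\leq C\,\cG(g,\Id)=C\,\cG(\Id,g^{-1})$ for $g\in F$. Hence Lemma \ref{lem:green} gives
\[\eta_{\xi,v}(K)\leq C\,U(v,K)<\infty.\]

By the cocycle relation, the measure $\sum_g\cK(g,\xi)\delta_{(g^{-1}\xi,g^{-1}v)}$ is conformal. It is carried by one orbit, hence it is ergodic, and it is the only conformal measure on this orbit up to a factor. We conclude with Lemma \ref{lem:conf}.
\end{proof}

\begin{proof}[Proof of Theorem C]
In view of Propositions \ref{prop:orig} and \ref{prop:atomic}, it remains to show that the list is complete. Let $\eta$ be minimal and let $\rho$ be the corresponding ergodic measure. Then $\rho$ is carried either by the invariant set $X=\{(\xi,v)\,;\,v\notin H_\xi\}$ or by its complement.

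The group $PSL(2,\mathbb R)$ acts simply transitively on the pairs which consist of a line $H$ and a point $v\in\bV$ outside $H$. The set $X$ is mapped continuously and equivariantly to this space, and $\Gamma$ is discrete. Hence $\Gamma$ acts properly on $X$. An ergodic measure on $X$ is therefore carried by one orbit, and in this case $\eta$ is proportional to some $\eta_{\xi,v}$.

Assume now that $v\in H_\xi$, $\rho$-a.e. Each limit point of $\Gamma$ is either parabolic or conical (see \cite{BM}). We first exclude the countably many $\xi$ for which $H_\xi$ is parabolic.

Since the fibres of $\xi\mapsto H_\xi$ have at most two points, such a $\xi$ is fixed by a unipotent element $h\neq\Id$ of $\Gamma$. This element fixes every $v\in H_\xi$. Replacing $h$ by $h^{-1}$ if necessary, we can assume that $h^n\to\xi$; then $h^n$ stays within a bounded distance of a geodesic ray. By (A1),
\[\cK(h,\xi)^n=\cK(h^n,\xi)\geq c/\cG(\Id,h^n).\]
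The right hand side tends to infinity, because $\sum_n\cG(\Id,h^n)\leq U(v,\{v\})<\infty$. Hence $\cK(h,\xi)>1$. For a compact set $A\subset\bV$ lying on $H_\xi$, conformality gives $\rho(\{\xi\}\times A)=\cK(h,\xi)\,\rho(\{\xi\}\times A)$, so this set is negligible.

Thus $H_\xi$ is conical for $\rho$-a.e.\ $(\xi,v)$. We fix such a pair, and we choose distinct $h_i\in\Gamma$ such that $h_io$ converges to $H_\xi$ within a bounded distance of a hyperbolic geodesic ray. Then $|h_i^{-1}v|\to0$.

After extraction, $h_i^{-1}o$ and $h_i^{-1}H_\xi$ converge to distinct points of $\mathbb P^1$, while $h_i^{-1}$ and $h_i^{-1}\xi$ converge in $\Gamma\cup\partial\Gamma$. By continuity of Floyd's map, the last two limits are distinct. Hence the $h_i$ stay within a bounded distance of a geodesic ray of $\Gamma$ from $\Id$ to $\xi$. By (A1),
\[\mathbb P^\xi\{B_n=h_i\text{ for some }n\}=\frac{\cG(\Id,h_i)}{\cG(\Id,\Id)}\,\cK(h_i,\xi)\geq c>0.\]
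It follows that, with $\mathbb P^\xi$-probability at least $c$, the sequence $B_n$ visits infinitely many of the $h_i$. On this event $\liminf|v_n|=0$. By Lemma \ref{lem:conf} and Proposition \ref{prop:orig}, $\eta$ is proportional to $\nu\otimes\ell$.
\end{proof}

\begin{rema}
Let $\sigma$ be the measure on $\partial\Gamma$ which represents the constant function $1$. By (\ref{eq:martin}), an invariant Radon measure $\eta$ corresponds to $\rho=\sigma\otimes\eta$. For $\eta=\mathrm{Leb}$ this measure is carried by $X$. Hence, in the situation of Theorem C, Lebesgue measure is an integral of the atomic measures $\eta_{\xi,v}$, whereas it is minimal in the situation of Theorem B.
\end{rema}

\begin{thebibliography}{99}
\bibitem{Aa} J. Aaronson, \emph{An introduction to infinite ergodic theory}, Math. Surveys Monogr. 50, Amer. Math. Soc., 1997.
\bibitem{AHPTZ} M. Alhalimi, T. Hutchcroft, M. Pan, O. Tamuz, T. Zheng, Infinite stationary measures of co-compact group actions, arXiv:2410.23600.
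\bibitem{An} A. Ancona, Positive harmonic functions and hyperbolicity, in \emph{Potential theory, surveys and problems}, Lecture Notes in Math. 1344, Springer, 1988, 1--23.
\bibitem{At} G. Atkinson, Recurrence of co-cycles and random walks, \emph{J. London Math. Soc.} 13 (1976), 486--488.
\bibitem{BBE} M. Babillot, P. Bougerol, L. \'Elie, The random difference equation $X_n=A_nX_{n-1}+B_n$ in the critical case, \emph{Ann. Probab.} 25 (1997), 478--493.
\bibitem{BM} A. Beardon, B. Maskit, Limit points of Kleinian groups and finite sided fundamental polyhedra, \emph{Acta Math.} 132 (1974), 1--12.
\bibitem{Be} T. B\'enard, Radon stationary measures for a random walk on $\mathbb T^d\times\mathbb R$, arXiv:2006.05742.
\bibitem{BQ1} Y. Benoist, J.-F. Quint, Mesures stationnaires et ferm\'es invariants des espaces homog\`enes, \emph{Ann. of Math.} 174 (2011), 1111--1162.
\bibitem{BQ2} Y. Benoist, J.-F. Quint, On the regularity of stationary measures, \emph{Israel J. Math.} 226 (2018), 1--14.
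\bibitem{BPS} J. Bochi, R. Potrie, A. Sambarino, Anosov representations and dominated splittings, \emph{J. Eur. Math. Soc.} 21 (2019), 3343--3414.
\bibitem{De} J. Deny, Sur l'\'equation de convolution $\mu=\mu*\sigma$, \emph{S\'eminaire Brelot--Choquet--Deny} 4 (1959--60), expos\'e 5.
\bibitem{Fl} W. Floyd, Group completions and limit sets of Kleinian groups, \emph{Invent. Math.} 57 (1980), 205--218.
\bibitem{Fu1} H. Furstenberg, Noncommuting random products, \emph{Trans. Amer. Math. Soc.} 108 (1963), 377--428.
\bibitem{Fu2} H. Furstenberg, The unique ergodicity of the horocycle flow, in Lecture Notes in Math. 318, Springer, 1973, 95--115.
\bibitem{GL} Y. Guivarc'h, \'E. Le Page, Spectral gap properties for linear random walks and Pareto's asymptotics for affine stochastic recursions, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 52 (2016), 503--574; arXiv:1204.6004.
\bibitem{GR} Y. Guivarc'h, A. Raugi, Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence, \emph{Z. Wahrsch. Verw. Gebiete} 69 (1985), 187--242.
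\bibitem{GU} Y. Guivarc'h, R. Urban, Semigroup actions on tori and stationary measures on projective spaces, \emph{Studia Math.} 171 (2005), 33--66.
\bibitem{Ke} H. Kesten, Renewal theory for functionals of a Markov chain with general state space, \emph{Ann. Probab.} 2 (1974), 355--386.
\bibitem{LL} O. Landesberg, E. Lindenstrauss, On Radon measures invariant under horospherical flows on geometrically infinite quotients, \emph{Int. Math. Res. Not.} (2022).
\bibitem{Lu} A. Lubotzky, \emph{Discrete groups, expanding graphs and invariant measures}, Progr. Math. 125, Birkh\"auser, 1994.
\bibitem{Me} S. Mentemeier, On Kesten's multivariate Choquet--Deny lemma, arXiv:1302.5284.
\bibitem{Sa} O. Sarig, Invariant Radon measures for horocycle flows on Abelian covers, \emph{Invent. Math.} 157 (2004), 519--551.
\bibitem{Sh} O. Shwartz, The conformal measures of a normal subgroup of a cocompact Fuchsian group, arXiv:1911.07797.
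\bibitem{Wo} W. Woess, \emph{Random walks on infinite graphs and groups}, Cambridge Tracts in Math. 138, Cambridge Univ. Press, 2000.
\end{thebibliography}

\end{document}
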